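\documentclass[12pt]{amsproc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}

\title[Two-intersection sets with respect to lines]{Two-intersection sets with respect to lines are trivial in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a set of points of $\PG(r,q)$, $r\ge 4$, having exactly two intersection numbers with lines is a point, a hyperplane, or the complement of one of these. This settles, in every dimension except three, a problem left open by Tallini Scafati in 1972. It follows that $\mathcal{H}(2d-1,q^2)$, $d \ge 5$, has no hemisystem with respect to its next-to-maximal subspaces.
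\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a set of points of $\PG(r,q)$, and let $1\le k<r$. The set $K$ has \emph{type $(m,n)_k$}, where $m<n$, if every $k$-dimensional subspace meets it in $m$ or $n$ points and both numbers occur. Points, hyperplanes and their complements have such a type for every $k$, and are called \emph{trivial}.

For $k=r-1$ there are many nontrivial examples, which correspond to two-weight codes and give strongly regular graphs. The case $k=1$ is tied to two other problems. First, a set of type $(m,n)_1$ is equivalent to a tactical decomposition with two point classes and two line classes. Cameron and Liebler \cite{CL} conjectured that for $r\ge3$ these arise only from the trivial sets.

The second problem concerns hemisystems. A \emph{hemisystem} of a polar space is a set of maximals containing half of the maximals on each point. Lansdown and Niemeyer \cite{LN} constructed such sets on the parabolic quadrics of every rank. The strongest version of the definition asks for half of the maximals on each next-to-maximal subspace. Vanhove \cite{Vanhove} showed that such a set in $\mathcal{H}(2d-1,q^2)$, $d\ge3$, would give a new distance regular graph, in the family left open by Weng's classification \cite{Weng}. We shall see that it would also give a nontrivial set of type $(m,n)_1$ in $\PG(d-1,q^2)$.

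In this paper we classify the sets of type $(m,n)_1$ in dimension at least four.

\begin{theorem}\label{main}
For all $r\ge4$ and all prime powers $q$, every set of type $(m,n)_1$ in $\PG(r,q)$ is trivial.
\end{theorem}

\begin{corollary}\label{cor:subspaces}
For all $k\ge1$, all $r\ge k+4$ and all prime powers $q$, every set of type $(m,n)_k$ in $\PG(r,q)$ is trivial.
\end{corollary}

\begin{corollary}\label{cor:hemi}
For $d\ge5$, no set of maximals of $\mathcal{H}(2d-1,q^2)$ contains exactly half of the maximals on each next-to-maximal subspace.
\end{corollary}

Sets of type $(m,n)_k$ were investigated by Tallini Scafati \cite{TS72,TS76}. She proved that a nontrivial set of type $(m,n)_1$ in dimension $r\ge3$ can exist only when $q$ is an odd square, and she determined its parameters. The question of existence remained open. The closest earlier result is due to Ihringer \cite{Ihringer}, who showed that sets of type $(m,n)_k$ are trivial once $r$ exceeds a bound depending on $k$ and $q$. His bound comes from the Graham--Leeb--Rothschild theorem and is a Ramsey number. Our bounds do not depend on $q$. Our method does not decide the case $r=3$.

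Corollary \ref{cor:hemi} was stated for $d\ge3$ and $q\neq3$ by Adriaensen, De Beule, D'haeseleer and Mattheus \cite{ADDM}. They have since declared it unproven, because of an error in the literature on which it rested. Our proof is independent of that literature.

We work modulo the characteristic $p$. A nontrivial set gives a function $f$ on the lines of $\PG(4,q)$ with $f^2=1$. Using the Smith normal form of Chandler, Sin and Xiang \cite{CSX}, we split it as $f=u+v$. We then realise each term of $u$ and $v$ as the trace of a Frobenius map on a vector bundle over the Grassmannian. The construction of these maps is modelled on the divided Frobenius of crystalline cohomology \cite{Mazur}, but uses none of that theory. Fulton's trace formula \cite{Fulton} shows that $u^2$, $u^4$, $u^3v$, $uv^3$ and $v^4$ all sum to zero over the lines, and this is incompatible with $f^2=1$.

\section{Background}\label{Background}

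This section collects the known results that we need. From here until the end of the proof of Theorem \ref{main}, apart from Lemma \ref{lem:TS}, we take $q=p^t$ with $p$ an odd prime. Indices $j$ are read modulo $t$.

\subsection{The parameters}

\begin{lemma}[Tallini Scafati {\cite[XIII]{TS72}}]\label{lem:TS}
Let $K$ be a nontrivial set of type $(m,n)_1$ in $\PG(r,q)$, where $r\ge3$ and $q$ is any prime power. Then $q$ is an odd square and, after replacing $K$ by its complement if necessary,
\[
m=\tfrac12(q+1),\qquad n=\tfrac12(q+1)+\sqrt q.
\]
\end{lemma}

\subsection{Monomials and their sums over subspaces}

Let $R$ be the ring of integers of the unramified extension of $\mathbb{Q}_p$ with residue field $\F_q$. Let $\nu_p$ be its valuation and $T\colon\F_q\to R$ the Teichm\"uller map, with the convention $T(0)^0=1$. Let $V=\F_q^5$, with coordinates $x_1,\dots,x_5$. For an $R$-valued function $g$ on the points of $\PG(4,q)$ and a subspace $W$, we write $g(W)$ for the sum of $g$ over the points of $W$.

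These functions have an $R$-basis consisting of the monomials $T^\alpha=\prod_i T(x_i)^{\alpha_i}$, where $0\le\alpha_i\le q-1$, the sum $\sum_i\alpha_i$ is divisible by $q-1$, and not all $\alpha_i$ equal $q-1$ \cite[Lemma 2.1]{CSX}.

Given nonnegative integers $\lambda_0,\dots,\lambda_{t-1}$, the cyclic system
\begin{equation}\label{cyclic}
ps_{j+1}-s_j=\lambda_j
\end{equation}
has the unique rational solution $s_j=(q-1)^{-1}\sum_{k=0}^{t-1}\lambda_{j+k}p^k$. This solution consists of positive integers precisely when $\sum_j\lambda_jp^j$ is a positive multiple of $q-1$. Write $\alpha_i=\sum_j\alpha_{ij}p^j$ in base $p$. For $\alpha\ne0$, the \emph{type} $(s_0,\dots,s_{t-1})$ of $\alpha$ is the solution for $\lambda_j=\sum_i\alpha_{ij}$; see \cite{BS,CSX}. Put
\[
w_k(\alpha)=\sum_j\max(0,k-s_j),\qquad w_k(0)=0.
\]

\begin{lemma}[Wan \cite{Wan}; Chandler, Sin and Xiang \cite{CSX}]\label{lem:CSX}
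Let $k\in\{2,3\}$, and let $W$ range over the $k$-dimensional vector subspaces of $V$.
\begin{enumerate}
\item $T^\alpha(W)$ is always divisible by $p^{w_k(\alpha)}$.
\item If $g=\sum_\alpha g_\alpha T^\alpha$ and $g(W)$ is always divisible by $p^N$, then $\nu_p(g_\alpha)+w_k(\alpha)\ge N$ for all $\alpha$.
\end{enumerate}
\end{lemma}

Part (1) is \cite[Lemma 4.4]{CSX}. By \cite[Theorem 3.3]{CSX}, the $p$-adic invariant factors of the map $g\mapsto(g(W))_W$ are exactly the numbers $p^{w_k(\alpha)}$. Comparing the greatest common divisors of the maximal minors shows that the functions $W\mapsto p^{-w_k(\alpha)}T^\alpha(W)$ are linearly independent modulo $p$. This gives (2).

\subsection{Carries}

The following form of Stickelberger's congruence describes the Teichm\"uller lift of a sum.

\begin{lemma}\label{lem:carry}
Let $0\le a\le q-1$ have base $p$ digits $a_j$. Then for all $y,y'\in\F_q$,
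\[
T(y+y')^a\equiv\sum\kappa(\beta,\beta')\,T(y)^\beta T(y')^{\beta'}\pmod q.
\]
The sum is over the $\beta,\beta'\in\{0,\dots,q-1\}$ whose digits satisfy $\beta_j+\beta'_j+c_j=a_j+pc_{j+1}$ for a (necessarily unique) cyclic sequence $c_j\in\{0,1\}$. With $c=\sum_jc_j$, the coefficients lie in $R$ and satisfy
\[
\kappa(\beta,\beta')\equiv(-p)^c\prod_j\frac{a_j!}{\beta_j!\,\beta'_j!}\pmod{p^{c+1}}.
\]
\end{lemma}

\begin{proof}
If $a=0$, then every nonzero solution has $c=t$, and the statement is clear. Let $a>0$. Expand a nontrivial additive character as $\psi(y)=\sum_{\beta=0}^{q-1}\gamma_\beta T(y)^\beta$. Then $\gamma_0=1$, $\gamma_{q-1}=-q/(q-1)$, and the other coefficients are Gauss sums divided by $q-1$. By Stickelberger's congruence \cite[Section 11.2]{BEW}, there is $\varpi$ with $\varpi^{p-1}=-p$ such that each $\gamma_\beta$ equals $\varpi^{\sum_j\beta_j}/\prod_j\beta_j!$ times a unit congruent to $1$ modulo $\varpi$.

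Multiply $\psi(\xi y+\xi y')=\psi(\xi y)\psi(\xi y')$ by $T(\xi)^{-a}$ and sum over $\xi\ne0$. This gives the expansion with $\kappa=\gamma_\beta\gamma_{\beta'}/\gamma_a$, over the pairs with $\beta+\beta'=a+c_0(q-1)$ and $c_0\in\{0,1\}$. These are the stated pairs, and they satisfy $\sum_j(\beta_j+\beta'_j-a_j)=(p-1)c$. Finally $\kappa\in R$, since the function being expanded is $R$-valued.
\end{proof}

\subsection{The trace formula}

An additive map $\varphi$ between vector bundles is \emph{$p^i$-linear} if $\varphi(b\eta)=b^{p^i}\varphi(\eta)$ for all local functions $b$ and sections $\eta$. Such maps induce maps on cohomology, and the tensor product of two $p^i$-linear maps is $p^i$-linear.

\begin{lemma}[Fulton \cite{Fulton}]\label{lem:Fulton}
Let $X$ be a projective variety over $\F_q$, and let $\Phi$ be a $q$-linear endomorphism of a vector bundle $\cE$ on $X$. Writing $\cE_x$ for the fibre at $x$, we have
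\[
\sum_{x\in X(\F_q)}\tr(\Phi\mid\cE_x)=\sum_i(-1)^i\tr(\Phi\mid H^i(X,\cE)).
\]
\end{lemma}

If $X$ is smooth and projective, its canonical bundle $\omega$ carries the \emph{Cartier operator} $C$, an additive surjection $\omega\to\omega$ with $C(b^p\eta)=bC(\eta)$; see \cite[Section 1.3]{BK}. It is bijective on the one-dimensional top cohomology of $\omega$. On an affine space with coordinates $y_1,\dots,y_N$, it kills $G\,dy_1\cdots dy_N$ precisely when no monomial of $G$ has all its exponents congruent to $-1$ modulo $p$. We call such a polynomial $G$ \emph{negligible}. Every sum of partial derivatives is negligible.

\section{Main result}

We first express the line sums of monomials as traces. We then prove two vanishing results and deduce Theorem \ref{main}.

Let $X$ be the Grassmannian of lines of $\PG(4,q)$, a smooth projective variety of dimension $6$. Let $\cS\subset V\otimes\cO_X$ be the tautological bundle of rank $2$, and let $\cN\subset V^*\otimes\cO_X$ be its annihilator. Then $\det\cN\cong\det\cS$ and $\omega\cong(\det\cS)^{5}$. Let $Y\subset X\times\mathbb{P}^4$ be the variety of incident pairs, $J$ its ideal sheaf, $Y'$ the subscheme defined by $J^2$, and $\pi$ the projection to $X$. Define vector bundles on $X$ by
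\[
\cF(s)=R^1\pi_*\cO_{Y'}(-s)\quad(s\ge1),\qquad
\cE(1)=\cF(1),\qquad
\cE(s)=R^1\pi_*\cO_Y(-s)\quad(s\ge2).
\]
There is a restriction map $\rho\colon\cF(s)\to\cE(s)$, which is the identity for $s=1$. We have $\cE(2)\cong\det\cS$. Since $\cO_Y(-1)$ has no cohomology on the fibres of $\pi$, multiplication gives $\cE(1)\cong\cN\otimes\cE(2)$.

For computations we use the chart $U\cong\mathbb{A}^6$ of lines $z_3=z_4=z_5=0$, where
\[
z_i=x_i-A_ix_1-B_ix_2\qquad(i=3,4,5).
\]
In \v Cech cohomology, a section of $\cF(s)$ over $U$ is a combination of monomials
\[
z^cx_1^{-\ell_1}x_2^{-\ell_2},\qquad c=(c_3,c_4,c_5),\quad\ell_1+\ell_2=s+|c|.
\]
Such a monomial is zero unless $\ell_1,\ell_2\ge1$ and $|c|\le1$, and the remaining ones form a basis. Put $\epsilon(1)=1$ and $\epsilon(s)=0$ for $s\ge2$. Then those with $|c|=\epsilon(s)$ form a basis of $\cE(s)$.

Next we define $\Fr\colon\cE(s)\to\cF(ps)$. For $s\ge2$ it is induced by the $p$th power map $\cO_Y(-s)\to\cO_{Y'}(-ps)$, which is well defined because $J^p\subseteq J^2$. For $s=1$ we use the integer polynomials
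\[
\delta(y_1,\dots,y_N)=\frac{y_1^p+\dots+y_N^p-(y_1+\dots+y_N)^p}{p}.
\]
For a linear form $z=\sum_ib_ix_i$, let $\delta_x(z)=\delta(b_1x_1,\dots,b_5x_5)$. Set
\[
\Fr(z\eta)=\delta_x(z)\Fr(\eta)\qquad(z\in\cN,\ \eta\in\cE(2)).
\]

\begin{lemma}\label{lem:Fr}
This defines a $p$-linear map $\Fr\colon\cE(1)\to\cF(p)$. If $\Fr'$ is the map defined using another basis $x'_1,\dots,x'_5$ of $V^*$, and $z=\sum_kb_kx'_k$, then
\[
\Fr(z\eta)=\Fr'(z\eta)+\sum_k\delta_x(x'_k)\Fr(b_k\eta).
\]
\end{lemma}

\begin{proof}
The definition of $\delta$ shows that, for linear forms $y_1,\dots,y_N$,
\begin{equation}\label{delta}
\delta_x\Big(\sum_ky_k\Big)\equiv\sum_k\delta_x(y_k)+\delta(y_1,\dots,y_N)
\end{equation}
modulo the span of $x_1^p,\dots,x_5^p$. Each $x_i^p$ annihilates $\Fr(\eta)$: over $U$ the latter is a multiple of $(x_1x_2)^{-p}$, and $x_i^p=A_i^px_1^p+B_i^px_2^p+z_i^p$ for $i\ge3$. If the $y_k$ lie in $\cN$, then the last term of \eqref{delta} lies in $J^2$. Hence $\delta_x(z)\Fr(\eta)$ is additive in $z\in\cN$. As $\delta_x(bz)=b^p\delta_x(z)$, the first claim follows. For the second, take $y_k=b_kx'_k$ in \eqref{delta}.
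\end{proof}

A form $h$ of degree $ps'-s$ in $x_1,\dots,x_5$ now gives a $p$-linear map
\[
\varphi_h\colon\cE(s')\to\cE(s),\qquad\varphi_h(\eta)=\rho\big(h\Fr(\eta)\big).
\]
Let $\alpha\ne0$ have type $(s_j)$, and put $h_j=\prod_ix_i^{\alpha_{ij}}$. By \eqref{cyclic}, $\varphi_{h_j}$ maps $\cE(s_{j+1})$ to $\cE(s_j)$. Thus
\[
\Phi_\alpha=\varphi_{h_0}\circ\varphi_{h_1}\circ\dots\circ\varphi_{h_{t-1}}
\]
is a $q$-linear endomorphism of $\cE(s_0)$. For a line $L$ of $\PG(4,q)$, let $f_\alpha(L)\in\F_q$ be the reduction modulo $p$ of $p^{-w_2(\alpha)}T^\alpha(L)$.

\begin{lemma}\label{lem:trace}
If $\alpha\ne0$ and $w_2(\alpha)<t$, then $f_\alpha(L)=-\tr(\Phi_\alpha\mid\cE(s_0)_L)$ for every line $L$.
\end{lemma}

\begin{proof}
The definitions are symmetric in the coordinates, so we may assume that $L\in U$, with parameters $A_i,B_i\in\F_q$. Put $w=w_2(\alpha)=\sum_j\epsilon(s_j)$. We expand both sides over the same index set.

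A \emph{pattern} consists of digits $0\le\beta_{ij},\beta'_{ij}<p$ and carries $c_{ij}\in\{0,1\}$, for $i=3,4,5$ and all $j$, together with positive integers $\ell_{1j},\ell_{2j}$, such that
\begin{equation}\label{pattern}
\begin{gathered}
\beta_{ij}+\beta'_{ij}+c_{ij}=\alpha_{ij}+pc_{i,j+1},\\
p\ell_{1,j+1}-\ell_{1j}=\alpha_{1j}+\sum_i\beta_{ij},\qquad
p\ell_{2,j+1}-\ell_{2j}=\alpha_{2j}+\sum_i\beta'_{ij}.
\end{gathered}
\end{equation}
Adding these equations and using uniqueness in \eqref{cyclic} gives $\ell_{1j}+\ell_{2j}=s_j+\sum_ic_{ij}$. Hence $\sum_ic_{ij}\ge\epsilon(s_j)$. Call a pattern \emph{minimal} if equality holds for every $j$, and put
\[
\Sigma=\sum_{\text{minimal}}\ \prod_{i=3}^5\prod_j\frac{\alpha_{ij}!}{\beta_{ij}!\,\beta'_{ij}!}\big(A_i^{\beta_{ij}}B_i^{\beta'_{ij}}\big)^{p^j}\in\F_q.
\]

On the one hand,
\[
(q-1)T^\alpha(L)=\sum_{y_1,y_2\in\F_q}T(y_1)^{\alpha_1}T(y_2)^{\alpha_2}\prod_{i=3}^5T(A_iy_1+B_iy_2)^{\alpha_i}.
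\]
Expand the last three factors by Lemma \ref{lem:carry}. The sum $\sum_yT(y)^N$ is $q$ if $N=0$, is $q-1$ if $N$ is a positive multiple of $q-1$, and is $0$ otherwise. Since $w<t$, multiples of $q$ may be discarded. By \eqref{cyclic}, the surviving terms are indexed by the patterns. The term of a pattern is divisible by $p^{\sum c_{ij}}$, so only the minimal ones matter modulo $p^{w+1}$. Therefore $f_\alpha(L)=-(-1)^w\Sigma$.

On the other hand, put $y=A_ix_1$ and $y'=B_ix_2$, so that $x_i=y+y'+z_i$ and
\begin{equation}\label{deltaz}
\delta_x(z_i)=\frac{(y+y'+z_i)^p-y^p-y'^p-z_i^p}{p}.
\end{equation}
Let $0\le a<p$ and $c'\in\{0,1\}$. We have $(a+p)!/p\equiv-a!\pmod p$, so the multinomial theorem gives
\[
x_i^a\,\delta_x(z_i)^{c'}\equiv(-1)^{c'}\sum\frac{a!}{\beta!\,\beta'!}\,y^\beta y'^{\beta'}z_i^c,
\]
summed over $\beta,\beta'<p$ and $c\le1$ with $\beta+\beta'+c=a+pc'$. The congruence is modulo $z_i^2$ if $c'=0$, and modulo $(z_i^2,y^p,y'^p)$ if $c'=1$. The omitted terms do not contribute to $\varphi_{h_j}$, since $\delta_x(z_i)$ occurs only multiplied by $(x_1x_2)^{-p}$.

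Consequently the matrix entry of $\varphi_{h_j}$ from the basis element with data $((c_{i,j+1})_i,\ell_{1,j+1},\ell_{2,j+1})$ to the one with data $((c_{ij})_i,\ell_{1j},\ell_{2j})$ is
\[
(-1)^{\epsilon(s_{j+1})}\sum\prod_{i=3}^5\frac{\alpha_{ij}!}{\beta_{ij}!\,\beta'_{ij}!}A_i^{\beta_{ij}}B_i^{\beta'_{ij}},
\]
summed over the digits satisfying \eqref{pattern} for this $j$. In the matrix of $\Phi_\alpha$, the entries of $\varphi_{h_j}$ are raised to the power $p^j$. So the trace is $(-1)^w\Sigma$.
\end{proof}

We turn to cohomology. Write $\cE(s_1,\dots,s_N)=\cE(s_1)\otimes\dots\otimes\cE(s_N)$, and call a bundle \emph{acyclic} if all its cohomology vanishes. Exterior multiplication gives a surjection
\[
\det\colon\cE(1,1,1,2)\to\det\cN\otimes(\det\cS)^4\cong\omega.
\]
Suppose that at least three of $s_1,\dots,s_4$ equal $1$. A \emph{test map} $\cE(s_1,\dots,s_4)\to\omega$ is obtained by reordering the factors so that $s_1=s_2=s_3=1$, and then applying $\det\circ(1\otimes1\otimes1\otimes\lambda)$. Here $\lambda\colon\cE(s_4)\to\cE(2)$ is multiplication by a form of degree $s_4-2$ if $s_4\ge2$, and is contraction of $\cN$ with a vector $\xi\in V$ if $s_4=1$.

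\begin{lemma}\label{lem:cohomology}\leavevmode
\begin{enumerate}
\item If $s_1,s_2\le2$, then $\cE(s_1,s_2)$ is acyclic.
\item Let $\cE=\cE(s_1,\dots,s_4)$, where at least three $s_a$ are at most $2$. Then $H^i(X,\cE)=0$ for $i\ne6$, and $H^6(X,\cE)=0$ unless at least three $s_a$ equal $1$.
\item If at least three $s_a$ equal $1$, then a class in $H^6(X,\cE)$ killed by every test map is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Y$, the bundle $\pi^*\cS$ has the subbundle $\cL_1=\cO_Y(-1)$ and the quotient $\cL_2=\pi^*\cS/\cL_1$. The projection $Y\to\mathbb{P}^4$ is a $\mathbb{P}^3$-bundle, and $\cL_2$ has degree $-1$ on its fibres. Hence $\cL_1^a\cL_2^b$ is acyclic for $1\le b\le3$, has the cohomology of $\cO_{\mathbb{P}^4}(-a)$ for $b=0$, and has no cohomology below degree $3$ for $b=4$. For a vector bundle $\mathcal G$ on $X$ and $s\ge2$,
\[
H^i(X,\mathcal G)=H^i(Y,\pi^*\mathcal G),\qquad H^i(X,\mathcal G\otimes\cE(s))=H^{i+1}(Y,\pi^*\mathcal G\otimes\cL_1^s).
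\]
Since $\cS^*\otimes\det\cS\cong\cS$, there is an exact sequence
\[
0\to\cE(1)\to V^*\otimes\cE(2)\to\cS\to0.
\]
Using it for each factor $\cE(1)$, we resolve a tensor product by a complex $D^0\to D^1\to\cdots$, in which the summands of $D^l$ contain $l$ factors $\cS$.

In (1), the pullback of each $D^l$ is filtered by bundles $\cL_1^a\cL_2^b$ with $b\in\{1,2\}$ or $(a,b)=(2,0)$. All of these are acyclic.

In (2), for $l\le3$, each summand of $D^l$ has the form $\cS^{\otimes l}\otimes(\det\cS)^{3-l}\otimes\cE(s)$ with $s\ge2$. Its cohomology is computed on $Y$ from line bundles with $3-l\le b\le3$. So it is acyclic for $l\le2$. For $l=3$ only $\cL_1^{s+3}$ contributes, and the cohomology is concentrated in degree $3$, of dimension $\dim\mathrm{Sym}^{s-2}V^*$. The term $D^4$ is zero or $\cS^{\otimes4}$. It has no cohomology below degree $3$, since $\cO_{\mathbb{P}^4}(-4)$ is acyclic. It follows that $H^i(X,\cE)=0$ for $i<6$, and that there is a natural injection
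\begin{equation}\label{inject}
H^6(X,\cE)\hookrightarrow H^3(X,D^3),
\end{equation}
which is bijective if $D^4=0$. As $\dim X=6$, and $D^3=0$ when fewer than three $s_a$ equal $1$, this proves (2).

For (3), first let $\cE=\cE(1,1,1,s)$ with $s\ge2$. Then $H^6(X,\cE)$ has dimension $\dim\mathrm{Sym}^{s-2}V^*$, and by Serre duality its dual is $\mathrm{Hom}(\cE,\omega)$. A nonzero form gives a nonzero test map, so the test maps fill this dual space.

Now let $\cE=\cE(1,1,1,1)$. Then $H^3(X,D^3)$ is a sum of four copies of $V^*\otimes H^3(X,\cS^{\otimes3}\otimes\cE(2))$, one for each factor. By naturality of \eqref{inject}, a nonzero class has nonzero image in $H^6(X,\cE(1,1,1,2))$ under the contraction of some factor with some vector. The case $s=2$ completes the proof.
\end{proof}

The next lemma deals with the cohomology that survives.

\begin{lemma}\label{lem:zero}
For $a=1,\dots,4$ let $h_a$ be a form of degree $ps'_a-s_a$. Suppose that at least three $s_a$ are at most $2$, and that at most two $s'_a$ equal $1$. Then
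\[
\varphi=\varphi_{h_1}\otimes\dots\otimes\varphi_{h_4}\colon\cE(s'_1,\dots,s'_4)\to\cE(s_1,\dots,s_4)
\]
induces the zero map on every cohomology group.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cohomology}, we may assume that $s_1=s_2=s_3=1$, and it suffices to show that $\tau\varphi$ vanishes on $H^6$ for each test map $\tau=\det\circ(1\otimes1\otimes1\otimes\lambda)$. If $s_4\ge2$ we absorb $\lambda$ into $h_4$. So we may also assume that either $s_4=2$ and $\lambda=1$, or $s_4=1$ and $\lambda$ is contraction with $\xi$. The Cartier operator is bijective on $H^6(X,\omega)$, so it is enough to prove that
\begin{equation}\label{goal}
C\circ\tau\circ\varphi=0.
\end{equation}

Call the index $a$ \emph{special} if $s'_a=1$, and \emph{ordinary} otherwise. Let $\sigma\le2$ be the number of special indices. We prove \eqref{goal} over $\overline{\F}_q$, for all forms $h_a$ and all choices of coordinates, by induction on $\sigma$.

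\smallskip
\emph{Step 1: choice of coordinates.} The condition \eqref{goal} is linear in each $h_a$. For special $a$, the form $h_a$ has degree $p-s_a<p$. Forms of such a degree are spanned by the powers of the linear forms in any nonempty Zariski open set. We may therefore assume that the special $h_a$ are powers of linearly independent linear forms. Choose a basis $x'_1,\dots,x'_5$ which begins with these forms.

By Lemma \ref{lem:Fr}, replacing $\Fr$ by $\Fr'$ in a special factor changes $\varphi_{h_a}$ by a sum of composites $\cE(1)\to\cE(2)\to\cE(s_a)$. In each composite the first map is $\cO_X$-linear and the second has the form $\varphi_h$. These terms satisfy \eqref{goal} by induction. So we may change coordinates, and assume that each special $h_a$ involves only $x_1$ and $x_2$.

\smallskip
\emph{Step 2: computation on the chart.} The map in \eqref{goal} is $\cO_X$-linear, so we may test it over $U$ on a tensor product of basis elements $\eta_a$. For $a\le3$ write
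\[
\varphi_{h_a}(\eta_a)=\sum_{i=3}^5G_{ai}\frac{z_i}{x_1x_2},\qquad\text{and write}\qquad\lambda\varphi_{h_4}(\eta_4)=\frac{G_4}{x_1x_2}.
\]
The units on $U$ are constants. So we must show that the polynomial $G=\det(G_{ai})\,G_4$ in the $A_i$ and $B_i$ is negligible.

If $a$ is special, then $\eta_a=z_k/(x_1x_2)$ for some $k=k(a)$. By \eqref{deltaz} and Step 1, the entries $G_{ai}$, or $G_4$ if $a=4$, involve only $A_k$ and $B_k$. Moreover, for $a\le3$ we have $G_{ai}=0$ unless $i=k$. Choose a set $Z\subseteq\{3,4,5\}$ of size $3-\sigma$ containing no $k(a)$.

If $a$ is ordinary, then $\eta_a=x_1^{-\ell_1}x_2^{-\ell_2}$. Introduce indeterminates $y_a,y'_a$ and the point
\[
P_a=(y_a,\ y'_a,\ A_3y_a+B_3y'_a,\ A_4y_a+B_4y'_a,\ A_5y_a+B_5y'_a).
\]
For a form $H$, let $[H]_a$ be the coefficient of $y_a^{p\ell_1-1}(y'_a)^{p\ell_2-1}$ in $H(P_a)$. For ordinary $a\le3$, Taylor's formula gives $G_{ai}=[\partial_iH_a]_a$, where $H_a=h_a$ and $\partial_i=\partial/\partial x_i$.

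If the index $4$ is ordinary, then $G_4=[H_4]_4$ for a form $H_4$ with constant coefficients. For $s_4=2$ take $H_4=h_4$. For $s_4=1$ we have
\[
G_4=\sum_{i\ge3}(\xi_i-A_i\xi_1-B_i\xi_2)[\partial_ih_4]_4,
\]
and we may take $H_4=\sum_{i=1}^5\xi_i\partial_ih_4$. Indeed, the derivatives of $h_4(P_4)$ with respect to $y_4$ and $y'_4$ do not contain the selected monomial. Hence $[\partial_1h_4]_4=-\sum_{i\ge3}A_i[\partial_ih_4]_4$, and likewise for $\partial_2$ and the $B_i$.

\smallskip
\emph{Step 3: $G$ is negligible.} Let $O$ be the set of the $4-\sigma$ ordinary indices. Let $\widetilde G$ be obtained from $G$ by replacing each $[H]_a$ with $H(P_a)$. Then $G$ is the coefficient in $\widetilde G$ of a monomial in the $y_a,y'_a$. It therefore suffices to show that $\widetilde G$ is negligible as a polynomial in the $A_i,B_i$ over the field $E=\overline{\F}_q(y_a,y'_a:a\in O)$.

Take a separate vector of five variables $\mathbf x_a$ for each $a\in O$. Let $\partial_{ai}$ be differentiation with respect to the $i$th entry of $\mathbf x_a$, and put $\Theta=\prod_{a\in O}H_a(\mathbf x_a)$. Let $\Delta$ be the $3\times3$ determinant with row $(\partial_{ai})_i$ for ordinary $a\le3$, and row $(G_{ai})_i$ for special $a\le3$. Then $\widetilde G$ is the value of $\Delta\Theta$ at $\mathbf x_a=P_a$, multiplied by $G_4$ if $4$ is special.

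The entries coming from special indices do not involve $A_i$ or $B_i$ for $i\in Z$. For such $i$, the chain rule shows that under the substitution $\mathbf x_a=P_a$ the operators
\begin{equation}\label{ops}
\sum_{a\in O}y_a\partial_{ai}\qquad\text{and}\qquad\sum_{a\in O}y'_a\partial_{ai}\qquad(i\in Z)
\end{equation}
become $\partial/\partial A_i$ and $\partial/\partial B_i$.

Work in the commutative ring generated over $E$ by the $\partial_{ai}$ and by the $A_k,B_k$ with $k\notin Z$. The matrix with rows $(y_a)_{a\in O}$ and $(y'_a)_{a\in O}$ has rank $2$, so its null space in $E^O$ has dimension $2-\sigma$. Modulo the operators \eqref{ops}, each vector $(\partial_{ai})_{a\in O}$ with $i\in Z$ is a combination of a fixed basis of this null space. The special rows of $\Delta$ vanish in the columns indexed by $Z$. So these $3-\sigma$ columns become combinations of $2-\sigma$ fixed columns, and the determinant becomes zero.

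Thus $\Delta$ lies in the ideal generated by \eqref{ops}. Hence $\widetilde G$ is a sum of partial derivatives with respect to the $A_i$ and $B_i$, and is negligible.
\end{proof}

\begin{corollary}\label{cor:sums}
Let $\alpha^1,\dots,\alpha^4$ be nonzero, with $w_2(\alpha^a)<t$ and with types $(s^a_j)_j$. Let $L$ range over the lines of $\PG(4,q)$.
\begin{enumerate}
\item If $s^1_j,s^2_j\le2$ for some $j$, then $\sum_Lf_{\alpha^1}(L)f_{\alpha^2}(L)=0$.
\item If for some $j$ at least three $s^a_j$ are at most $2$, and at most two $s^a_{j+1}$ equal $1$, then $\sum_L\prod_{a=1}^4f_{\alpha^a}(L)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:trace}, each summand is the trace at $L$ of the tensor product $\Phi$ of the relevant maps $\Phi_{\alpha^a}$. This $\Phi$ is a composite of $t$ maps, one for each $j$. For the given $j$, the corresponding map is zero on cohomology, by Lemma \ref{lem:cohomology}(1) or Lemma \ref{lem:zero}. Now apply Lemma \ref{lem:Fulton}.
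\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $K$ is nontrivial. By Lemma \ref{lem:TS}, we may assume that $q=p^t$ with $p$ odd and $t=2e$, and that every line meets $K$ in $\frac12(q+1)$ or $\frac12(q+1)+\sqrt q$ points. Restrict to a subspace $\PG(4,q)$. Let $\chi$ be $1$ on $K$ and $-1$ elsewhere, so that $\chi(L)=\sqrt q\pm\sqrt q$ for every line $L$.

Let $\Pi$ be a plane, and put $\theta=q^2+q+1$. Summing $(\chi(L)-\sqrt q)^2=q$ over the lines of $\Pi$ gives
\[
\chi(\Pi)^2+q\theta-2\sqrt q\,(q+1)\chi(\Pi)+q\theta=q\theta,
\]
so $\chi(\Pi)=\sqrt q\,(q+1)\pm q$. The integer-valued function $g=\chi-\sqrt q$ therefore satisfies
\[
g(L)=\sqrt q\,(\pm1-q),\qquad g(\Pi)=q\,(\pm1-q\sqrt q).
\]
Let $f(L)$ be the reduction of $p^{-e}g(L)$ modulo $p$. Then $f^2=1$.

Write $g=\sum_\alpha g_\alpha T^\alpha$. By Lemma \ref{lem:CSX},
\[
\nu_p(g_\alpha)\ge0,\qquad\nu_p(g_\alpha)+w_2(\alpha)\ge e,\qquad\nu_p(g_\alpha)+w_3(\alpha)\ge2e.
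\]
Hence $f=\sum_{\alpha\in\mathcal A}\mu_\alpha f_\alpha$ with $\mu_\alpha\in\F_q$, where $\mathcal A$ is the set of $\alpha$ with $\nu_p(g_\alpha)+w_2(\alpha)=e$. For $\alpha\in\mathcal A$ we have $w_2(\alpha)\le e$ and $w_3(\alpha)-w_2(\alpha)\ge e$. So $\alpha\ne0$, at most $e$ entries of its type equal $1$, and at least $e$ entries are at most $2$. We can thus choose $I_\alpha\subset\Z/t\Z$ with
\[
|I_\alpha|=e,\qquad s_j\le2\ \text{ for }j\in I_\alpha,\qquad s_j\ge2\ \text{ for }j\notin I_\alpha.
\]
Write $f=u+v$, where $u$ collects the terms with $0\in I_\alpha$ and $v$ collects the others. By Corollary \ref{cor:sums}(1) with $j=0$,
\begin{equation}\label{two}
\sum_Lu^2=0.
\end{equation}

Now take $\alpha^1,\dots,\alpha^4\in\mathcal A$, and let $m_j$ be the number of $a$ with $j\in I_{\alpha^a}$. The $m_j$ have average $2$. If $m_0\ne2$, then going round $\Z/t\Z$ we find $j$ with $m_j\ge3$ and $m_{j+1}\le2$. This $j$ satisfies the hypothesis of Corollary \ref{cor:sums}(2). Therefore
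\begin{equation}\label{four}
\sum_Lu^4=\sum_Lu^3v=\sum_Luv^3=\sum_Lv^4=0.
\end{equation}
From $f^2=1$, \eqref{two} and \eqref{four} we obtain
\[
0=\sum_Lu^2(u+v)^2=\sum_Lu^2v^2.
\]
The number of lines is $1$ modulo $p$, so
\[
1=\sum_L(u+v)^4=6\sum_Lu^2v^2=0,
\]
a contradiction.
\end{proof}

In the two remaining proofs $q$ is any prime power, and dimensions of subspaces are vector space dimensions. We use the fact that a nonempty proper subset of a projective space, other than a line, has at least two intersection numbers with lines. This follows by counting its points along the lines through a point inside it and a point outside it.

\begin{proof}[Proof of Corollary \ref{cor:subspaces}]
Put $b=k+1$, $N=r+1$ and $[i]=(q^i-1)/(q-1)$. Let $W$ be an $i$-space with $i\ge b$. Averaging $(|K\cap B|-m)(|K\cap B|-n)=0$ over the $b$-spaces $B\le W$ shows that $|K\cap W|$ is a root of
\[
F_i(x)=x(x-1)-\gamma[i-1]x+\frac{mn\,[i][i-1]}{[b][b-1]},\qquad\text{where }\gamma=\frac{m+n-1}{[b-1]}.
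\]
The discriminant $d_i$ of $F_i$ is a polynomial of degree at most $2$ in $q^i$, with $d_1=1$ and $d_0=(1-\gamma/q)^2$.

The Grassmann graph is connected, so some $(b-1)$-space $S$ lies both on a $b$-space with $m$ points of $K$ and on one with $n$ points. The $b$-spaces of the second kind on $S$ form a nonempty proper set $K'$ of points of the quotient $\PG(r-k,q)$. For $W\ge S$, the number $|K\cap W|$ equals $(n-m)|K'\cap W/S|$ plus a constant depending on $\dim W$. So $K'$ has two intersection numbers with lines, and it is trivial by Theorem \ref{main}.

It follows that either $d_{b+i}=(n-m)^2$ for $i=0,1,2$, or $d_{b+i}=(n-m)^2q^{2i}$ for $i=0,1,2$. As $d_1=1$, either $d_i=1$ for all $i$, or $d_i=q^{2i-2}$ for all $i$. Taking $i=b$ and $i=0$, we find that $n-m=1$ and $\gamma\in\{0,2q\}$, or $n-m=q^{b-1}$ and $\gamma=q\pm1$. Up to complementation, $(m,n)$ is therefore $(0,1)$ or $([b-1],[b])$.

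In the first case $K$ is a point. In the second, the roots of $F_N$ are $[N-1]$ and $[N]$, so $|K|=[N-1]$. If a line missed $K$, the $b$-spaces on it would contain on average $[N-1][b-2]/[N-2]<[b-1]$ points of $K$. So $K$ meets every line. By its size, it meets each line through an outside point exactly once. Hence $K$ is a subspace, and so a hyperplane.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hemi}]
Each next-to-maximal subspace lies on $q+1$ maximals, so $q$ is odd. Let $\chi$ be $1$ on the given set and $-1$ on the other maximals. Choose disjoint maximals $M$ and $M'$ with $\chi(M)=1$. For $W\le M'$ put $M_W=W\oplus(W^\perp\cap M)$.

Let $\dim W=2$. The maximals on $W^\perp\cap M$ are the points of a generalised quadrangle of order $(q,q^2)$. In it, $M$ and $M_W$ are not collinear, and their common neighbours are the $M_P$ for the $q^2+1$ points $P$ of $W$. Since $\chi$ sums to zero on every line of the quadrangle, it lies in the eigenspace of the collinearity graph for the eigenvalue $-(q^2+1)$.

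Denote projection onto this eigenspace by a bar. After scaling, the projections of two points have inner product $1$, $-1/q$ or $1/q^2$ according as the points are equal, collinear or neither. So $q\overline M+q\overline{M_W}+\sum_P\overline{M_P}$ has squared length
\[
(2q^2+2)+2(q^2+1)-4(q^2+1)=0.
\]
Hence $\sum_P\chi(M_P)=-q(1+\chi(M_W))\in\{0,-2q\}$.

The set $\{P:\chi(M_P)=-1\}$ in $M'\cong\PG(d-1,q^2)$ thus meets every line in $\frac12(q^2+1)$ or $\frac12(q^2+1)+q$ points. Both numbers lie strictly between $1$ and $q^2$. So the set is nonempty, proper and nontrivial, contrary to Theorem \ref{main}.
\end{proof}

\section{Concluding Remarks}

Theorem \ref{main} fails for $r=2$. If $q$ is an odd square, a union of $\frac12(q+1)$ disjoint Baer subplanes of $\PG(2,q)$ has the parameters of Lemma \ref{lem:TS}. Only the case $r=3$ is therefore undecided, the smallest instance being a set of type $(5,8)_1$ in $\PG(3,9)$. Our argument breaks down there because, on the Grassmannian of lines of $\PG(3,q)$, the bundle $\cE(2,2,2,2)$ is the canonical bundle and is not acyclic.

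Theorem \ref{main} confirms the conjecture of Cameron and Liebler on tactical decompositions when there are two classes and $r\ge4$. Corollary \ref{cor:hemi} does not cover ranks $3$ and $4$, nor the stronger conjecture of Bamberg, Lansdown and Lee \cite{BLL} on symplectic polar spaces.

The proof uses little about $K$ itself. It shows that, for $q$ an odd square, no integer weighting of the points of $\PG(4,q)$ has all its line sums congruent to $\pm\sqrt q$ modulo $p\sqrt q$ and all its plane sums divisible by $q$. It would be interesting to know whether Corollary \ref{cor:sums} has an analogue for the maximals of a polar space which bounds the dimension of the subspaces that a hemisystem can halve.

\end{document}
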